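\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CBbb}{\mathbb C}
\newcommand{\PBbb}{\mathbb P}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\gfrak}{\mathfrak g}
\newcommand{\mfrak}{\mathfrak m}
\newcommand{\afrak}{\mathfrak a}
\newcommand{\pfrak}{\mathfrak p}
\newcommand{\Afrak}{\mathfrak A}
\newcommand{\Nfrak}{\mathfrak N}
\newcommand{\Sfrak}{\mathfrak S}
\newcommand{\sofrak}{\mathfrak{so}}
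\newcommand{\slfrak}{\mathfrak{sl}}
\newcommand{\one}{\mathbf 1}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Modular invariants and irreducibility of conformal blocks]{Modular invariants, rank-level duality, and irreducibility of conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 81T40, Secondary 14H60, 17B67, 18M20, 20F36}

\begin{abstract}
This paper determines when the monodromy of conformal blocks with many marked points is irreducible. Fix any simple Lie algebra and level, or any unitary modular category, and a set of weights that generates the category. We prove that the pure braid group acts irreducibly whenever these weights occur often enough if and only if no nontrivial module category has all of them on the diagonal of its modular invariant. The same condition gives irreducibility of the Hitchin/TUY connection in every genus. For theories without conformal extensions we also prove a converse to rank-level duality: the flat maps between bundles of conformal blocks have a basis indexed by braided equivalences. As applications, we find all irreducible summands of odd orthogonal conformal blocks with many spin weights at large odd level, and we obtain an ADE classification for $\slfrak(2)$ at all levels.
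\end{abstract}

\maketitle

\section{Introduction}

Let $\gfrak$ be a simple complex Lie algebra, and fix a level $\ell\geq 1$. The integrable highest weight modules of $\widehat\gfrak$ at level $\ell$ are the simple objects of a unitary modular category $\Ccal=\Ccal(\gfrak,\ell)$. For weights $\vec\lambda=(\lambda_1,\ldots,\lambda_n)$ and $\mu$, set
$$
T(\vec\lambda)=\lambda_1\otimes\cdots\otimes\lambda_n\ ,\qquad \Vcal_\mu(\vec\lambda)=\Hom(\mu,T(\vec\lambda))\ ,\qquad \Vcal(\vec\lambda)=\Vcal_{\one}(\vec\lambda)\ .
$$
These are spaces of conformal blocks on $\PBbb^1$. Up to scalars, the monodromy of the KZ connection on them is given by the action of the pure braid group
\begin{equation}\label{eqn:rho}
\rho_{\vec\lambda}:\CBbb[P_n]\lra \End(T(\vec\lambda))=\bigoplus_\mu\End(\Vcal_\mu(\vec\lambda))\ .
\end{equation}
The map $\rho_{\vec\lambda}$ is surjective exactly when the nonzero $\Vcal_\mu(\vec\lambda)$ are irreducible and pairwise nonisomorphic.

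Irreducibility is known in a number of cases where the braid matrices or Dehn twists can be analyzed directly. For the vector representation of $\slfrak(m)$ it follows from work of Wenzl \cite{We1}, and Freedman-Larsen-Wang \cite{FLW} determined the closures of the Jones representations. Lehrer-Zhang \cite{LZ} proved surjectivity for strongly multiplicity free modules of generic quantum groups. For $\slfrak(2)$ in higher genus there are results of Roberts \cite{Ro} and Detcherry-Godfard-Santharoubane \cite{DGS} at prime roots of unity, and of Koberda-Santharoubane \cite{KS} when one point carries the fundamental weight.

There are also many reducible examples. Following a question of Nakanishi-Tsuchiya \cite{NT}, Mukhopadhyay-Wentworth \cite{MW} used the rank-level duality map to show that conformal blocks for $\sofrak(2r+1)$ with certain spin weights are in general reducible. On closed surfaces, Andersen-Fjelstad \cite{AF} obtained invariant subspaces from Frobenius algebras in $\Ccal$ (see also Romaidis-Runkel \cite{RR}). In all of these examples the reducibility comes from a conformal extension or a symmetry of the theory. It is natural to ask whether there can be any other cause.

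We show that there is none once the number of marked points is large. The results hold for every unitary modular category, and they are described in the following subsections.

\subsection{Modular invariants and irreducibility}
An indecomposable module category $\Mcal$ over $\Ccal$ has a \emph{modular invariant} $Z(\Mcal)$, which is a matrix of nonnegative integers indexed by the weights (see Section \ref{sec:module}). For the trivial module category $\Mcal=\Ccal$ it is the identity matrix. The set of \emph{exponents} of $\Mcal$ is
$$
\Exp(\Mcal):=\{\lambda\mid Z(\Mcal)_{\lambda\lambda}\neq 0\}\ .
$$
For a set of weights $\Lambda$, we write $\vec\lambda\supset N\Lambda$ if each element of $\Lambda$ occurs at least $N$ times in $\vec\lambda$. The remaining entries of $\vec\lambda$ are arbitrary. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Ccal$ be a unitary modular category, and let $\Lambda$ be a set of simple objects that generates $\Ccal$. Then the following are equivalent.
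\begin{enumerate}
\item The only indecomposable module category $\Mcal$ with $\Lambda\subset\Exp(\Mcal)$ is $\Ccal$ itself.
\item There is $N$ such that $\rho_{\vec\lambda}$ is surjective whenever $\vec\lambda\supset N\Lambda$.
\item There is $N$ such that $\Vcal(\vec\lambda)$ is zero or irreducible under $P_n$ whenever $\vec\lambda\supset N\Lambda$.
\end{enumerate}
\end{theorem}

No assumption is made on the level, on fusion multiplicities, or on the eigenvalues of the braiding. That (1) is necessary is in the spirit of \cite{AF,RR}. The main point is that it is sufficient.

If $\Lambda$ generates a proper subcategory, one has to disregard the module categories that this subcategory cannot distinguish from $\Ccal$. We call these \emph{trivial on $\Lambda$} (see Definition \ref{def:trivial}).

\begin{theorem}\label{thm:general}
Let $\Lambda$ be any set of simple objects in a unitary modular category. There is $N$ with the following property. If $\vec\lambda\supset N\Lambda$ and all entries of $\vec\lambda$ lie in $\Lambda$, then $\rho_{\vec\lambda}$ is surjective if and only if every indecomposable $\Mcal$ with $\Lambda\subset\Exp(\Mcal)$ is trivial on $\Lambda$.
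\end{theorem}

The diagonal entries of the modular invariants also measure the amount of reducibility. When all weights are equal, the full braid group $B_n$ acts.

\begin{theorem}\label{thm:growth}
Let $\lambda$ be a simple object in a unitary modular category, and let $z$ be the maximum of $Z(\Mcal)_{\lambda\lambda}$ over all indecomposable $\Mcal$. Then the dimension of the commutant of $B_n$ on $\bigoplus_\mu\Hom(\mu,\lambda^{\otimes n})$ lies between two positive constant multiples of $n^{z-1}$.
\end{theorem}

\subsection{Hitchin connection}
Let $\Vcal^g(\vec\lambda)$ be the space of conformal blocks on an $n$-pointed curve of genus $g$. It is a projective representation of the pure mapping class group, and for $\Ccal(\gfrak,\ell)$ this is the monodromy of the Hitchin/TUY connection (cf.\ \cite{TUY,BK}).

\begin{theorem}\label{thm:genus}
Suppose that the conditions of Theorem \ref{thm:main} hold. Then there is $N$, independent of $g$, such that $\Vcal^g(\vec\lambda)$ is zero or irreducible for all $g\geq 0$ and all $\vec\lambda\supset N\Lambda$.
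\end{theorem}

\subsection{A converse to rank-level duality}
A braided equivalence $\phi:\Ccal\to\Ccal'$ induces flat isomorphisms $\Vcal_\mu(\vec\lambda)\to\Vcal_{\phi(\mu)}(\phi(\vec\lambda))$. A duality between two theories is the case where $\Ccal'$ is the second theory with its braiding reversed. A category is \emph{completely anisotropic} if it has no connected \'etale algebra other than $\one$. For $\Ccal(\gfrak,\ell)$ this says that the vertex algebra has no proper conformal extension.

\begin{theorem}\label{thm:converse}
Let $\Ccal$ and $\Ccal'$ be completely anisotropic unitary modular categories. There is $N$ with the following property. Let $\vec\lambda$ and $\vec\lambda'$ be $n$-tuples of simple objects such that $\lambda_i$ and $\lambda_i'$ have the same twist for each $i$. Suppose that, among the pairs $(\lambda_i,\lambda_i')$ occurring at least $N$ times, the first entries generate $\Ccal$ and the second entries generate $\Ccal'$. If $\Vcal_\mu(\vec\lambda)\neq 0$, then
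$$
\Hom_{P_n}\bigl(\Vcal_\mu(\vec\lambda),\Vcal_{\mu'}(\vec\lambda')\bigr)
$$
has a basis indexed by the isomorphism classes of braided equivalences $\phi:\Ccal\to\Ccal'$ with $\phi(\mu)\simeq\mu'$ and $\phi(\lambda_i)\simeq\lambda_i'$ for all $i$.
\end{theorem}

\subsection{Odd orthogonal algebras and spin weights}
Let $\sigma$ be the diagram automorphism of $\widehat{\sofrak}(2r+1)$, $r\geq 2$. The reducible braid group representations in \cite{MW} have odd level, and all of their spin weights are fixed by $\sigma$. The next result shows that this condition is sharp, and it gives the number of summands.

\begin{corollary}\label{cor:so}
Let $\ell\geq 3$ be odd, and assume that $\Ccal(\sofrak(2r+1),\ell)$ is completely anisotropic. For each $r$ this excludes only finitely many $\ell$. There is $N$ such that the following holds whenever $\vec\lambda$ contains at least $N$ spin weights and $\Vcal(\vec\lambda)\neq 0$.
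\begin{enumerate}
\item If some spin weight in $\vec\lambda$ is not fixed by $\sigma$, then $\Vcal(\vec\lambda)$ is irreducible under $P_n$.
\item Otherwise, $\Vcal(\vec\lambda)$ is the sum of two nonisomorphic irreducible representations.
\end{enumerate}
\end{corollary}

For example, by \cite[Table 1.1]{Ga} the corollary applies to $\sofrak(5)$ at every odd level $\ell\geq5$ other than $7$. For $\slfrak(2)$ all module categories are known, and the exceptional levels can be included. Label the weights by $j=0,\ldots,\ell$.

\begin{corollary}\label{cor:sl2}
Let $\Ccal=\Ccal(\slfrak(2),\ell)$ and $1\leq j\leq \ell-1$. Then $\CBbb[P_n]\to\End(j^{\otimes n})$ is surjective for all large $n$, except in the following cases, where surjectivity fails for all large $n$:
\begin{itemize}
\item[$(D)$] $\ell\geq 4$ and $j=\ell/2$;
\item[$(E_6)$] $\ell=10$ and $j\in\{3,4,6,7\}$;
\item[$(E_7)$] $\ell=16$ and $j\in\{4,6,8,10,12\}$;
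\item[$(E_8)$] $\ell=28$ and $j\in\{6,10,12,16,18,22\}$.
\end{itemize}
\end{corollary}

\subsection{Method and scope}
Intertwiners between conformal blocks are flat sections for the doubled theory. Taken over all $n$, these assemble into a graded commutative algebra in the doubled category. Its points are \'etale algebras, and in the cases of interest a local calculation shows that flat sections of large degree are spanned by correlators of these algebras (Theorem \ref{thm:flat}).

The model for this argument is the Conway-Parker theorem on components of Hurwitz spaces (cf.\ \cite[Appendix]{FV}), together with the ring of components of Ellenberg-Venkatesh-Westerland \cite{EVW}. The correlators are those of Fuchs-Runkel-Schweigert \cite{FRS}. The finiteness statement in Proposition \ref{prop:finite} is an analog of the Hilbert-Noether theorem; see \cite{Ve,CEO} for symmetric categories.

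\begin{remark}
The constant $N$ comes from a noetherian argument, and we do not estimate it. Nothing is claimed here for curves with few or no marked points.
\end{remark}

\section{Modular categories and basic properties}

We refer to \cite{BK,EGNO} for the general theory. For the unitarity of $\Ccal(\gfrak,\ell)$, see \cite{We2,Te}. In a unitary modular category $\Dcal$ the braiding $c$ is unitary, the trace is positive and faithful, and partial traces are positive maps. In particular, all representations of braid groups considered below are semisimple. We write $d_a$ and $\theta_a$ for the dimension and twist of a simple object $a$, and $\dim\Dcal=\sum_a d_a^2$. The fusion subcategory generated by a set $\Lambda$ is denoted by $\langle\Lambda\rangle$.

\subsection{\'Etale algebras}\label{sec:etale}
We allow algebras to be infinite direct sums of objects of $\Dcal$, and we call them \emph{finite} if they lie in $\Dcal$. An algebra $B$ with multiplication $m$ is \emph{commutative} if $m\circ c=m$. In that case one-sided ideals are two-sided, and $B^{\inv}:=\Hom(\one,B)$ is a commutative ring acting centrally on $B$. The functor $(-)^{\inv}$ is exact. For subobjects $Y,Y'\subset B$, the product $YY'$ is the image of $Y\otimes Y'$.

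A finite algebra $A$ is \emph{\'etale} if it is commutative and separable, and \emph{connected} if $A^{\inv}=\CBbb$. An $A$-module is \emph{local} if its action map is unchanged by the double braiding. A connected \'etale algebra is \emph{Lagrangian} if $A$ is its only simple local module. We use the following facts.
\begin{itemize}
\item[(E1)] A finite commutative algebra is connected \'etale if and only if it is simple. Its category of modules is then semisimple (\cite[Thm.\ 2.26]{CMSY} and \cite[Prop.\ 2.7]{DMNO}).
\item[(E2)] A homomorphism from a separable algebra to $B/I$ lifts to $B$ if the ideal $I$ is nilpotent. Indeed, one reduces to $I^2=0$ and lifts as a morphism of objects. The failure of multiplicativity is a Hochschild $2$-cocycle, which is a coboundary by separability (cf.\ \cite{AMS}).
\item[(E3)] In a connected \'etale algebra $A$, a product of nonzero subobjects is nonzero. For if $Y\neq0$, then $AY=A$ by (E1), and so $YY'=0$ implies $Y'\subset AYY'=0$.
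\end{itemize}

Given morphisms $f_i:W_i\to A$ to a commutative algebra, we call
\begin{equation}\label{eqn:correlator}
f_1f_2\cdots f_n:W_1\otimes\cdots\otimes W_n\lra A^{\otimes n}\lra A
\end{equation}
a \emph{correlator} of $A$. Composition with a braid only permutes the $f_i$. In particular, correlators are $P_n$-invariant. For the same reason, the statements below do not depend on the order of the tensor factors.

\subsection{The doubled category}\label{sec:double}
Let $\overline\Ccal$ be the opposite category of $\Ccal$, with braiding $c_{X,Y}^{-1}$. Duality identifies it with $\Ccal$ with the reversed braiding. For unitary modular categories $\Ccal$ and $\Ccal'$, the product $\Dcal=\Ccal\boxtimes\overline{\Ccal'}$ is unitary modular, and the twist of $a\boxtimes\bar b$ is $\theta_a\theta_b^{-1}$. Since composition identifies $\Hom(T(\vec\lambda),\mu)$ with $\Vcal_\mu(\vec\lambda)^*$, we have
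\begin{equation}\label{eqn:dictionary}
\Hom_\Dcal\Bigl(\bigotimes_{i=1}^n(\lambda_i\boxtimes\overline{\lambda_i'})\ ,\ \mu\boxtimes\overline{\mu'}\Bigr)^{P_n}=\Hom_{P_n}\bigl(\Vcal_\mu(\vec\lambda),\Vcal_{\mu'}(\vec\lambda')\bigr)\ .
\end{equation}

A braided equivalence $\phi$ between fusion subcategories $\Ccal_1\subset\Ccal$ and $\Ccal_1'\subset\Ccal'$ gives a connected \'etale algebra
$$
L_\phi=\bigoplus_{a\in\Ccal_1\text{ simple}}a\boxtimes\overline{\phi(a)}\ .
$$
Its multiplication is such that, under \eqref{eqn:dictionary}, the component in $\mu\boxtimes\overline{\phi(\mu)}$ of the correlator of the inclusions is the map
\begin{equation}\label{eqn:phi}
\Vcal_\mu(\vec\lambda)\lra\Vcal_{\phi(\mu)}(\phi(\vec\lambda))\ ,\qquad v\mapsto\phi(v)\ .
\end{equation}
The algebra $L_\phi$ is Lagrangian if $\Ccal_1=\Ccal$ and $\Ccal_1'=\Ccal'$. There are finitely many $\phi$ up to isomorphism \cite{ENO}. By \cite[Thm.\ 3.6]{DNO}:
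\begin{itemize}
\item[(E4)] Nonisomorphic $\phi$ give nonisomorphic algebras $L_\phi$. If $\Ccal$ and $\Ccal'$ are completely anisotropic, every connected \'etale algebra in $\Dcal$ is of this form.
\end{itemize}
When $\Ccal'=\Ccal$ and $\phi$ is the identity of $\langle\Lambda\rangle$ (resp.\ $\Ccal$), we write $L_\Lambda$ (resp.\ $L_\Ccal$) for $L_\phi$. These are the \emph{canonical algebras}.

\subsection{Module categories}\label{sec:module}
Module categories are always assumed to be semisimple. The category $\Ccal\boxtimes\overline\Ccal$ is the Drinfeld center of $\Ccal$, and we have the following (\cite[Secs.\ 3--5]{DMNO}, and \cite{ENO} for finiteness).
\begin{itemize}
\item[(E5)] There is a bijection $\Mcal\mapsto L(\Mcal)$ between indecomposable module categories over $\Ccal$ and Lagrangian algebras in $\Ccal\boxtimes\overline\Ccal$, with $L(\Ccal)=L_\Ccal$. There are finitely many of them. Every connected \'etale algebra in $\Ccal\boxtimes\overline\Ccal$ embeds in a Lagrangian one.
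\end{itemize}
The last assertion holds because the category of local modules is Witt trivial, and hence contains a Lagrangian algebra. By definition, $Z(\Mcal)_{ab}$ is the multiplicity of $a\boxtimes\bar b$ in $L(\Mcal)$.

\begin{definition}\label{def:trivial}
We say that $\Mcal$ is \emph{trivial on $\Lambda$} if the subalgebra of $L(\Mcal)$ generated by all copies of $\lambda\boxtimes\bar\lambda$, $\lambda\in\Lambda$, is isomorphic to $L_\Lambda$.
\end{definition}

\section{Two positivity arguments}

Throughout Sections 3--5, $\Dcal$ is a unitary modular category, $D=\dim\Dcal$, and $d=\lfloor D\rfloor$.

\subsection{A pigeonhole principle}
Any sequence of $|G|$ elements of a finite group $G$ has a consecutive block with trivial product. The following is an analog for fusion.

\begin{lemma}\label{lem:pigeon}
Let $Y$ be an object of $\Dcal$. For $0\leq i<j\leq d$, let $p_{ij}\in\End(Y^{\otimes d})$ be the projection onto the $\one$-isotypic part of the factors $i+1,\ldots,j$. Then $\sum_{i<j}p_{ij}$ is invertible.
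\end{lemma}

\begin{proof}
For a simple object $a$ and $0\leq j\leq d$, let $h_j\in\End(a\otimes Y^{\otimes d})$ be the double braiding of $a$ with the first $j$ factors. Set $H_a=\sum_jh_j$. For $i<j$, let $Y'$ be the product of the first $i$ factors and $Y''$ the product of the next $j-i$. The hexagon axiom gives
$$
h_i^{-1}h_j=(c_{a,Y'}^{-1}\otimes\id)(\id_{Y'}\otimes\, c_{Y'',a}c_{a,Y''}\otimes\id)(c_{a,Y'}\otimes\id)\ .
$$
Apply the partial trace $\tr_a$ over $a$. The resulting loop passes over $Y'$ twice, so it slides off $Y'$ and encircles only $Y''$. On the $b$-isotypic part of $Y''$ it acts by $s_{ab}/d_b$, where $s$ is the unnormalized $S$-matrix. By modularity, $\sum_ad_as_{ab}/d_b=D\,\delta_{b,\one}$. Hence
$$
\sum_ad_a\tr_a(h_i^{-1}h_j)=D\,p_{ij}\ .
$$
Taking adjoints gives the same formula for $h_j^{-1}h_i$. Since the $h_j$ are unitary,
$$
\sum_ad_a\tr_a(H_a^*H_a)=(d+1)D+2D\sum_{i<j}p_{ij}\ .
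$$
Each term on the left is a positive operator, and the term $a=\one$ equals $(d+1)^2$. Therefore $2D\sum p_{ij}\geq(d+1)(d+1-D)>0$.
\end{proof}

Thus $Y^{\otimes d}$ is the sum of the images of the $p_{ij}$. If $Y$ is a subobject of a commutative algebra, it follows that
\begin{equation}\label{eqn:pigeon}
Y^d\subset\sum_{k=1}^d(Y^k)^{\inv}\cdot Y^{d-k}\ .
\end{equation}
This also holds for infinite $Y$, by passing to finite subobjects.

We record a second consequence. Write $\supp(X)$ for the set of simple summands of $X$.

\begin{lemma}\label{lem:support}
Let $\Lambda$ be a set of simple objects in a unitary modular category.
\begin{enumerate}
\item Every simple object of $\langle\Lambda\rangle$ is a summand of a tensor product of elements of $\Lambda$.
\item There is $N$ such that $\supp(Y\otimes Y^*\otimes T(\vec\lambda))=\supp(T(\vec\lambda))$ whenever $\vec\lambda\supset N\Lambda$ and $Y$ is a nonzero summand of a tensor product of elements of $\Lambda$.
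\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda\in\Lambda$. By Lemma \ref{lem:pigeon}, $\one\subset\lambda^{\otimes e}$ for some $e\geq1$. Then $\lambda^*\subset\lambda^{\otimes(e-1)}$, which proves (1). It also gives
$$
\supp(\lambda^{\otimes n})\subset\supp(\lambda\otimes\lambda^*\otimes\lambda^{\otimes n})\subset\supp(\lambda^{\otimes(n+e)})\ .
$$
There are finitely many simple objects, so these are equalities for large $n$. This proves (2) for $Y=\lambda$. The general case follows by iteration, using $\one\subset Y\otimes Y^*$.
\end{proof}

By (1) and \eqref{eqn:phi}, if $\Lambda$ generates the domain of $\phi$, then the objects $\lambda\boxtimes\overline{\phi(\lambda)}$, $\lambda\in\Lambda$, generate the algebra $L_\phi$.

\subsection{Vanishing of exterior powers}
The next lemma will allow us to pass from $B_n$ to $P_n$. The proof adapts the argument of Doplicher-Haag-Roberts \cite{DHR} for permutation statistics. Let $b_1,b_2,\ldots$ be the standard braid generators.

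\begin{lemma}\label{lem:exterior}
Let $W$ be an object with $\theta_W=\id$. If $k>\dim W$, then $W^{\otimes k}$ has no nonzero subobject on which $b_1,\ldots,b_{k-1}$ all act by $-1$.
\end{lemma}

\begin{proof}
Let $e$ be the orthogonal projection onto the largest such subobject. On $W^{\otimes(k+1)}$, set $\pi=e\otimes\id_W$ and $u_i=-b_i$, so that $u_i\pi=\pi u_i=\pi$ for $i<k$. Let
$$
\tau_0=1\ ,\qquad\tau_j=u_{k-j+1}\cdots u_{k-1}u_k\quad(1\leq j\leq k)\ .
$$
The braid relations give $u_t\tau_j=\tau_ju_{t-1}$ for $k-j+1<t\leq k$. Hence, for $i<j$, the element $\tau_i^{-1}\tau_j$ is $\tau_j$ times a word in $u_1^{\pm1},\ldots,u_{k-1}^{\pm1}$, and
$$
\pi\tau_i^{-1}\tau_j\pi=\pi\tau_j\pi=\pi u_k\pi\ .
$$
With $\tau=\sum_j\tau_j$, we obtain
$$
(\tau\pi)^*(\tau\pi)=(k+1)\,\pi+\tfrac12k(k+1)\,\pi(u_k+u_k^{-1})\pi\ .
$$
Now $\tr\pi=\dim W\cdot\tr e$. Also $\tr(\pi u_k^{\pm1})=-\tr e$, because the partial trace of $c_{W,W}^{\pm1}$ is $\theta_W^{\pm1}=\id$. Taking traces gives $(k+1)(\dim W-k)\tr e\geq0$. Therefore $e=0$.
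\end{proof}

\section{Braided symmetric algebras}

\subsection{Finiteness}
Fix an object $E$ of $\Dcal$. Let $S_n=(E^{\otimes n})_{B_n}$ be the coinvariants, and let $S=\bigoplus_nS_n$. This quotient of the tensor algebra is commutative. Any morphism from $E$ to a commutative algebra extends uniquely to a homomorphism from $S$. Set $R=S^{\inv}=\bigoplus_nR_n$. We regard $S$, or an ideal of $S$, as an $R$-module by applying $\bigoplus_a\Hom(a,-)$, where $a$ runs over the simple objects.

\begin{proposition}\label{prop:finite}
The ring $R$ is a finitely generated $\CBbb$-algebra, and $S$ is a finitely generated $R$-module.
\end{proposition}

\begin{proof}
By \eqref{eqn:pigeon}, $S_n=\sum_{k=1}^dR_kS_{n-k}$ for all $n\geq d$. So $S_0,\ldots,S_{d-1}$ generate $S$ over the subring generated by $R_1,\ldots,R_d$. Taking invariants shows that $R$ is finite over this subring.
\end{proof}

\subsection{Points}
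For a connected \'etale algebra $A$, set $H_A=\Hom(E,A)$. Each $f\in H_A$ extends to a homomorphism $S\to A$. Taking invariants gives a character $z\mapsto z(f)$ of $R$, whose kernel we denote by $\mfrak_f$. Letting $f$ vary gives a graded homomorphism
$$
\mathrm{ev}_A:S\lra A\otimes\CBbb[H_A]\ .
$$
Conversely, for a maximal ideal $\mfrak\subset R$, let $\Nfrak_\mfrak$ be the sum of all ideals $I\subset S$ with $I^{\inv}\subset\mfrak$. Set $A_\mfrak=S/\Nfrak_\mfrak$.

\begin{proposition}\label{prop:points}
With this notation:
\begin{enumerate}
\item $\Nfrak_\mfrak^d\subset\mfrak S\subset\Nfrak_\mfrak$, and $A_\mfrak$ is connected \'etale;
\item for $f\in H_A$, the subalgebra of $A$ generated by $f(E)$ is isomorphic to $A_{\mfrak_f}$;
\item the morphism $H_A\to\Spec R$, $f\mapsto\mfrak_f$, is finite.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $(\mfrak S)^{\inv}=\mfrak$, we have $\mfrak S\subset\Nfrak_\mfrak$. By exactness, $\Nfrak_\mfrak^{\inv}=\mfrak$. Then \eqref{eqn:pigeon} gives $\Nfrak_\mfrak^d\subset\mfrak S$. The algebra $A_\mfrak$ is finite by Proposition \ref{prop:finite}. It is simple, because a strictly larger ideal than $\Nfrak_\mfrak$ has invariants equal to $R$. Now (1) follows from (E1).

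For (2), the kernel of $S\to A$ has invariants $\mfrak_f$, so it lies in $\Nfrak_{\mfrak_f}$. By (1), the image of $\Nfrak_{\mfrak_f}$ in $A$ is nilpotent, and so it is zero by (E3).

For (3), suppose that $z(f)=0$ for all homogeneous $z\in R$ of positive degree. Then $f(E)^d=0$ by \eqref{eqn:pigeon}, and so $f=0$. By the Nullstellensatz and the graded Nakayama lemma, $\CBbb[H_A]$ is finite over $R$.
\end{proof}

\subsection{Local structure}
We next give a condition under which $\mathrm{ev}_A$ detects the entire formal neighborhood of a point.

\begin{proposition}\label{prop:local}
Let $A=A_\mfrak$. Suppose that $\Hom_\Dcal(E,M)=0$ for every simple local $A$-module $M\not\simeq A$. Then the localization of $\ker(\mathrm{ev}_A)$ at $\mfrak$ is zero.
\end{proposition}

\begin{proof}
Fix $k\geq1$. Let $B=S/\mfrak^kS$, and let $f:E\to B$ be the natural map. Then $B$ is finite, and the kernel of $B\to A$ is nilpotent by Proposition \ref{prop:points}. By (E2) there is an algebra section $\iota:A\to B$. This makes $B$ into an $A$-module, which is local because $B$ is commutative.

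The submodule $\iota(A)f(E)$ is semisimple, and each of its simple quotients receives a nonzero morphism from $E$. By hypothesis, it is a sum of copies of $A$. Since $\Hom_A(A,B)=B^{\inv}$, it follows that $f(E)$ lies in the image of the algebra homomorphism
$$
A\otimes B^{\inv}\lra B\ .
$$
As $\Dcal$ is semisimple, $f$ lifts to a morphism $E\to A\otimes B^{\inv}$. This lift is an element of $H_A\otimes B^{\inv}$, that is, a homomorphism $\CBbb[H_A]\to B^{\inv}$. The composition
$$
S\xrightarrow{\ \mathrm{ev}_A\ }A\otimes\CBbb[H_A]\lra A\otimes B^{\inv}\lra B
$$
agrees with the quotient map on $E$, and hence on $S$. Thus $\ker(\mathrm{ev}_A)\subset\mfrak^kS$ for every $k$. The result follows from Proposition \ref{prop:finite} and Krull's intersection theorem.
\end{proof}

\section{Flat sections and correlators}

\subsection{Formulation of the result}
Let $(W_j)_{j\in J}$ be a finite family of objects of $\Dcal$ with trivial twist, and let $J_0\subset J$. For $\vec\jmath\in J^n$, set $W_{\vec\jmath}=W_{j_1}\otimes\cdots\otimes W_{j_n}$. The notation $\vec\jmath\supset NJ_0$ has the same meaning as before.

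\begin{definition}
A connected \'etale algebra $A$ is \emph{admissible} for $(J,J_0)$ if it is generated by the images of morphisms $W_j\to A$, $j\in J$, and $\Hom(W_j,A)\neq0$ for every $j\in J_0$.
\end{definition}

We say that a family $\Afrak$ of connected \'etale algebras \emph{spans at $\vec\jmath$} if every $P_n$-invariant morphism $W_{\vec\jmath}\to Y$, for every object $Y$, is a sum of morphisms $g\circ(f_1\cdots f_n)$. Here $f_1\cdots f_n$ is a correlator of some $A\in\Afrak$, and $g\in\Hom(A,Y)$.

\begin{theorem}\label{thm:flat}
Suppose that $\Hom(W_j,M)=0$ for every $j\in J$, every admissible $A$, and every simple local $A$-module $M\not\simeq A$. Then there is $N$ such that the admissible algebras span at every $\vec\jmath\supset NJ_0$.
\end{theorem}

The hypothesis holds, in particular, if all admissible algebras are Lagrangian.

\subsection{Polarization}
Let $W=\bigoplus_jW_j$, and let $U$ be a vector space with $\dim U\geq\dim W$. We apply Section 4 to $E=W\otimes U$. Then $S$ and $R$ are graded by $\nu=(\nu_j)\in\mathbb N^J$, where $\nu_j$ counts the factors $W_j$.

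Let $Q_\nu$ be the sum of the coinvariants $(W_{\vec\jmath})_{P_n}$ over all $\vec\jmath$ of multidegree $\nu$. The symmetric group $\Sfrak_n=B_n/P_n$ acts on $Q_\nu$, and
$$
S_\nu=F(Q_\nu)\ ,\qquad\text{where}\quad F(-)=(-\otimes U^{\otimes n})_{\Sfrak_n}\ .
$$
For a family $\Afrak$, let $K'_\nu(\Afrak)\subset Q_\nu$ be the sum over $\vec\jmath$ of the common kernels of all correlators of members of $\Afrak$. By semisimplicity, $\Afrak$ spans at $\vec\jmath$ if and only if $K'_\nu(\Afrak)=0$. Finally, let $K(\Afrak)=\bigcap_{A\in\Afrak}\ker(\mathrm{ev}_A)$. This is a multigraded ideal of $S$.

\begin{lemma}\label{lem:polarization}
We have $K_\nu(\Afrak)=F(K'_\nu(\Afrak))$. If this is zero, then $K'_\nu(\Afrak)=0$.
\end{lemma}

\begin{proof}
The correlators of $A$ assemble into an $\Sfrak_n$-equivariant morphism
$$
Q_\nu\lra A\otimes(\Hom(W,A)^*)^{\otimes n}\ .
$$
Applying $F$ gives $\mathrm{ev}_A$ on $S_\nu$. Since $F$ is exact, the first assertion follows.

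By Schur-Weyl duality, $F$ kills only the irreducible representations of $\Sfrak_n$ whose Young diagrams have more than $\dim U$ rows. The restriction of such a representation to $\Sfrak_k$, $k=\dim U+1$, contains the sign character. By unitarity, $Q_\nu$ embeds $B_n$-equivariantly in $W^{\otimes n}$. So Lemma \ref{lem:exterior} shows that none of these representations occurs in $Q_\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flat}}
Let $\Afrak$ be the family of admissible algebras, and write $K=K(\Afrak)$. Set $E_j=W_j\otimes U\subset S$. Let $\afrak_j\subset R$ be the ideal generated by the spaces $(E_j^k)^{\inv}$, $k\geq1$. By \eqref{eqn:pigeon},
\begin{equation}\label{eqn:aj}
E_j^d\subset\afrak_jS\ .
\end{equation}

Suppose that a maximal ideal $\mfrak$ contains none of the $\afrak_j$, $j\in J_0$. Then each $E_j$, $j\in J_0$, has nonzero image in $A_\mfrak$, and so $A_\mfrak$ is admissible. By Proposition \ref{prop:local}, the localization $K_\mfrak$ vanishes. Since $K$ is a finitely generated $R$-module, there is therefore $p$ with
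$$
\Bigl(\prod_{j\in J_0}\afrak_j\Bigr)^pK=0\ .
$$

Choose $q$ such that $K$ is generated by the $K_\kappa$ of total degree $|\kappa|\leq q$, and set $N=q+pd$. Suppose that $\nu_j\geq N$ for all $j\in J_0$. If $\kappa\leq\nu$ and $|\kappa|\leq q$, then by \eqref{eqn:aj},
$$
S_{\nu-\kappa}=\prod_{j\in J}E_j^{\nu_j-\kappa_j}\subset\Bigl(\prod_{j\in J_0}\afrak_j\Bigr)^pS\ .
$$
Hence $K_\nu=\sum_{|\kappa|\leq q}S_{\nu-\kappa}K_\kappa=0$. Lemma \ref{lem:polarization} completes the proof. \qed

\subsection{Separating algebras by correlators}
For the converse statements we need the following.

\begin{lemma}\label{lem:separate}
Let $\Afrak$ be a finite family of connected \'etale algebras. Let $A$ be admissible for $(J,J)$, and suppose that $A$ does not embed in any member of $\Afrak$. Then there are a tuple $\vec k$, containing every element of $J$, and a morphism $z:\one\to W_{\vec k}$ that is killed by all correlators of members of $\Afrak$, but not by some correlator of $A$.
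\end{lemma}

\begin{proof}
Take $U$ so large that there is $f\in H_A$ whose image generates $A$ and which is nonzero on each $E_j$. For $A'\in\Afrak$, let $\pfrak_{A'}$ be the kernel of $R\to\CBbb[H_{A'}]$. Suppose that $\pfrak_{A'}\subset\mfrak_f$. By Proposition \ref{prop:points}(3) and lying over, $\mfrak_f=\mfrak_{f'}$ for some $f'\in H_{A'}$. Then $A$ embeds in $A'$ by Proposition \ref{prop:points}(2), which is a contradiction.

So the prime ideal $\mfrak_f$ contains no $\pfrak_{A'}$. By \eqref{eqn:aj} and (E3), it contains no $\afrak_j$ either. Hence there is a multihomogeneous element $z_0\in\prod_{A'}\pfrak_{A'}\cdot\prod_j\afrak_j$ with $z_0(f)\neq0$. Its degree $\nu$ has all $\nu_j>0$, and $z_0\in K_\nu(\Afrak)^{\inv}$.

By Lemma \ref{lem:polarization}, $z_0$ is a sum of classes $z\otimes u_1\otimes\cdots\otimes u_n$, where $u_i\in U$ and $z:\one\to W_{\vec k}$ is killed by all correlators of members of $\Afrak$. The value of such a class at $f$ is a correlator of $A$ applied to $z$. One of these values is nonzero.
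\end{proof}

\section{Irreducibility in genus zero}

In this section $\Dcal=\Ccal\boxtimes\overline\Ccal$. We begin with a slightly stronger form of the implication (1)$\Rightarrow$(2) in Theorem \ref{thm:main}.

\begin{proposition}\label{prop:sufficient}
Suppose that $\Lambda$ generates $\Ccal$ and satisfies condition (1) of Theorem \ref{thm:main}. There is $N$ with the following property. Assume that $\theta_{\lambda_i}=\theta_{\lambda_i'}$ for all $i$, and that each pair $(\lambda,\lambda)$, $\lambda\in\Lambda$, occurs at least $N$ times among the $(\lambda_i,\lambda_i')$. Then every $P_n$-map $\Vcal_\mu(\vec\lambda)\to\Vcal_{\mu'}(\vec\lambda')$ is a scalar if $(\mu,\vec\lambda)=(\mu',\vec\lambda')$, and is zero otherwise.
\end{proposition}

\begin{proof}
Let $J$ be the set of pairs $(a,b)$ of simple objects with $\theta_a=\theta_b$. Set $W_{(a,b)}=a\boxtimes\bar b$ and $J_0=\{(\lambda,\lambda)\mid\lambda\in\Lambda\}$. By (E5), an admissible algebra $A$ embeds in some $L(\Mcal)$, and then $\Lambda\subset\Exp(\Mcal)$. By assumption, $L(\Mcal)\simeq L_\Ccal$. Since $A$ contains the generators $\lambda\boxtimes\bar\lambda$ of $L_\Ccal$, we get $A\simeq L_\Ccal$. This algebra is Lagrangian, so Theorem \ref{thm:flat} applies. Now use \eqref{eqn:dictionary}, and \eqref{eqn:phi} with $\phi=\id$.
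\end{proof}

For the rest of the section we take $J=J_0=\Lambda$ and $W_\lambda=\lambda\boxtimes\bar\lambda$. By \eqref{eqn:dictionary} and \eqref{eqn:phi}, for $\vec\lambda\in\Lambda^n$,
\begin{equation}\label{eqn:surjective}
\rho_{\vec\lambda}\ \text{is surjective}\iff\{L_\Lambda\}\ \text{spans at}\ \vec\lambda\ .
\end{equation}

\begin{proposition}\label{prop:necessary}
Suppose that some indecomposable $\Mcal$ with $\Lambda\subset\Exp(\Mcal)$ is not trivial on $\Lambda$.
\begin{enumerate}
\item There is $N$ such that $\rho_{\vec\lambda}$ is not surjective for any $\vec\lambda\supset N\Lambda$ with entries in $\Lambda$.
\item For every $N$, there is $\vec\lambda\supset N\Lambda$ such that $\Vcal(\vec\lambda)$ is nonzero and reducible.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A\subset L(\Mcal)$ be the subalgebra in Definition \ref{def:trivial}. It is \'etale by Proposition \ref{prop:points}, and hence admissible. It does not embed in $L_\Lambda$, since the image would contain the generators of $L_\Lambda$. Apply Lemma \ref{lem:separate} with $\Afrak=\{L_\Lambda\}$ to obtain $z:\one\to W_{\vec k}$.

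For (1), if $N$ is large we may reorder $\vec\lambda$ as a concatenation $(\vec k,\vec\lambda_0)$. A correlator for a concatenation is the product of correlators for the two parts. So every correlator of $L_\Lambda$ kills $z\otimes\id:W_{\vec\lambda_0}\to W_{\vec\lambda}$. By (E3), some correlator of $A$ does not. Therefore $\{L_\Lambda\}$ does not span at $\vec\lambda$.

For (2), let $\vec\lambda$ consist of $N$ copies of $\vec k$. Then $z^{\otimes N}$ is killed by the correlators of $L_\Lambda$, but not by the $\one$-component of some correlator of $A$. By \eqref{eqn:dictionary}, this component is a nonscalar $P_n$-endomorphism of $\Vcal(\vec\lambda)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Proposition \ref{prop:sufficient} gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is clear. Suppose that (1) fails for some $\Mcal\not\simeq\Ccal$. All Lagrangian algebras in $\Dcal$ have the same dimension, so $L(\Mcal)$ does not contain $L_\Lambda=L_\Ccal$. Hence $\Mcal$ is not trivial on $\Lambda$, and (3) fails by Proposition \ref{prop:necessary}(2). \qed

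\subsection{Proof of Theorem \ref{thm:general}}
One direction is Proposition \ref{prop:necessary}(1). For the other, assume that every indecomposable $\Mcal$ with $\Lambda\subset\Exp(\Mcal)$ is trivial on $\Lambda$. By (E5), an admissible algebra embeds in $L_\Lambda$. It contains the generators, so it is isomorphic to $L_\Lambda$. By \eqref{eqn:surjective}, it remains to check the hypothesis of Theorem \ref{thm:flat}.

Let $M$ be a simple local $L_\Lambda$-module with $\Hom(W_\lambda,M)\neq0$ for some $\lambda\in\Lambda$. Write $\Ccal_0=\langle\Lambda\rangle$. As a quotient of $W_\lambda\otimes L_\Lambda$, the module $M$ lies in $\Ccal_0\boxtimes\overline{\Ccal_0}$. The functor $x\mapsto(x\boxtimes\one)\otimes L_\Lambda$ is an equivalence from $\Ccal_0$ to the category of $L_\Lambda$-modules in $\Ccal_0\boxtimes\overline{\Ccal_0}$ (cf.\ \cite[Secs.\ 2.4 and 3.2]{DNO}). So $M\simeq(x\boxtimes\one)\otimes L_\Lambda$ for a simple object $x$, and $\lambda\subset x\otimes\lambda$.

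Restricting the locality condition along the unit of $L_\Lambda$ shows that $x\boxtimes\one$ has trivial double braiding with $L_\Lambda$. Thus $x$ is transparent in $\Ccal_0$. Since $\lambda\subset x\otimes\lambda$, this forces $\theta_x=1$. The transparent objects of $\Ccal_0$ with trivial twist form the category of representations of a finite group $G$ (cf.\ \cite[Sec.\ 9.9]{EGNO}). Let $O$ be the algebra of functions on $G$. It is connected \'etale, and it contains $x$.

The algebras $O\boxtimes\one$ and $L_\Lambda$ centralize each other, so $A'=(O\boxtimes\one)\otimes L_\Lambda$ is \'etale. It is connected, since $\Hom(\one,A')=\Hom(\one,O)$. If $x\not\simeq\one$, then
$$
\dim\Hom(W_\lambda,A')=\dim\Hom(\lambda,O\otimes\lambda)\geq2\ .
$$
Embedding $A'$ in a Lagrangian algebra gives $\Mcal$ with $\Lambda\subset\Exp(\Mcal)$ and $Z(\Mcal)_{\lambda\lambda}\geq2$. Such an $\Mcal$ is not trivial on $\Lambda$. Hence $x\simeq\one$ and $M\simeq L_\Lambda$. \qed

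\subsection{Proof of Theorem \ref{thm:growth}}
Apply Section 4 with $E=\lambda\boxtimes\bar\lambda$. As in \eqref{eqn:dictionary}, the dimension of the commutant is the length $l_n$ of $S_n$. By Proposition \ref{prop:points} and (E5), $\Spec R$ is covered by the images of the finitely many finite morphisms $H_{L(\Mcal)}\to\Spec R$. Hence $R$ has Krull dimension $z$.

Since $S$ is a faithful finitely generated graded $R$-module, $l_n$ agrees for large $n$ with a quasi-polynomial of degree $z-1$. This gives the upper bound, and the lower bound along one arithmetic progression. Now $S_{n+1}$ is a quotient of $E\otimes S_n$, so $l_{n+1}\leq Cl_n$ for a constant $C$. The lower bound for all $n$ follows. \qed

\section{Irreducibility in higher genus}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
Choose $N$ as in Proposition \ref{prop:sufficient} and Lemma \ref{lem:support}, and assume $\Vcal^g(\vec\lambda)\neq0$. Factorization along the meridians of the $g$ handles gives
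\begin{equation}\label{eqn:factorization}
\Vcal^g(\vec\lambda)=\bigoplus_{a_1,\ldots,a_g}\Vcal(\vec\lambda,a_1,a_1^*,\ldots,a_g,a_g^*)\ .
\end{equation}
The mapping classes of the cut surface preserve the summands. They include the group $P_{n+2g}$ and the twists about the meridians, and the latter act by the scalars $\theta_{a_i}$. Two summands with different scalars are nonisomorphic. If the scalars agree, Proposition \ref{prop:sufficient} applies. So the nonzero summands are irreducible and pairwise nonisomorphic, and any invariant subspace is a sum of some of them.

By Lemma \ref{lem:support}, $\Vcal(\vec\lambda)\neq0$. Factorizing instead along curves that separate off the handles, and taking trivial labels there, gives a subspace $\Vcal(\vec\lambda)\otimes H^{\otimes g}$. Here $H$ is the space of conformal blocks of the torus, with standard basis $\{e_a\}$. For $v\neq0$, the vector $v\otimes e_{\one}^{\otimes g}$ lies in the summand of \eqref{eqn:factorization} with all $a_i=\one$. The mapping class acting by the $S$-matrix in each handle sends it to a nonzero multiple of
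$$
v\otimes\Bigl(\sum_ad_ae_a\Bigr)^{\otimes g}\ ,
$$
which has a nonzero component in every summand. So an invariant subspace containing the summand with all $a_i=\one$ is the whole space. Any invariant subspace or its orthogonal complement contains that summand. This proves irreducibility.
\end{proof}

\section{Rank-level duality and examples}

\subsection{Proof of Theorem \ref{thm:converse}}
Let $\Dcal=\Ccal\boxtimes\overline{\Ccal'}$. Let $J$ be the set of pairs $(a,b)$ of simple objects with $\theta_a=\theta_b$, and set $W_{(a,b)}=a\boxtimes\bar b$. Since $J$ is finite, it suffices to find $N$ for a fixed subset $J_0$ whose first and second entries generate $\Ccal$ and $\Ccal'$.

By (E4), the admissible algebras are the $L_\phi$, where $\phi:\Ccal\to\Ccal'$ is a braided equivalence with $\phi(a)\simeq b$ for all $(a,b)\in J_0$. These are Lagrangian. By Theorem \ref{thm:flat}, the maps \eqref{eqn:phi} span the space of intertwiners once $N$ is large.

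To prove independence, fix $\phi$. Apply Lemma \ref{lem:separate} to the family $(W_j)_{j\in J_0}$, with $A=L_\phi$ and with $\Afrak$ the remaining admissible algebras. This gives $z:\one\to W_{\vec k}$. Let $Y$ be the tensor product of the first entries of $\vec k$. Then $\one\subset Y$. For large $N$ we may reorder the pairs $(\lambda_i,\lambda_i')$ so that they begin with $\vec k$, and write $T(\vec\lambda)=Y\otimes T(\vec\lambda_0)$. By Lemma \ref{lem:support},
$$
\mu\in\supp(Y\otimes T(\vec\lambda_0))\subset\supp(Y\otimes Y^*\otimes T(\vec\lambda_0))=\supp(T(\vec\lambda_0))\ .
$$
Now view a linear relation among the maps \eqref{eqn:phi} in the left hand side of \eqref{eqn:dictionary}, and compose it with $z\otimes\id$. All terms other than that of $\phi$ are killed. The map attached to $\phi$ becomes a nonzero multiple of the map \eqref{eqn:phi} on $\Vcal_\mu(\vec\lambda_0)\neq0$. So its coefficient vanishes. \qed

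\subsection{Proof of Corollary \ref{cor:so}}
Let $\Ccal=\Ccal(\sofrak(2r+1),\ell)$, with $\ell\geq3$ odd. We use three known results.
\begin{itemize}
\item For all but finitely many $\ell$, every connected \'etale algebra in $\Ccal$ is a sum of invertible objects (Gannon \cite{Ga}). The only nontrivial invertible object is $\ell\omega_1$. It has twist $-1$, so for these $\ell$ the category is completely anisotropic.
\item The proper fusion subcategories of $\Ccal$ contain no spin weights (Sawin \cite[Thm.\ 1]{Sa}). So any spin weight generates $\Ccal$.
\item The group of braided autoequivalences of $\Ccal$ has order two (Edie-Michell \cite[Thm.\ 1.1]{EM}). Its generator is the simple current autoequivalence, which fixes the weights of $\mathsf{SO}(2r+1)$ and acts by $\sigma$ on spin weights.
\end{itemize}
If $\vec\lambda$ contains enough spin weights, then one of them occurs as often as Theorem \ref{thm:converse} requires. Apply that theorem with $\Ccal'=\Ccal$, $\vec\lambda'=\vec\lambda$, and $\mu=\mu'=\one$. The commutant of $P_n$ on $\Vcal(\vec\lambda)$ has dimension $1$ in case (1) and dimension $2$ in case (2). \qed

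\subsection{Proof of Corollary \ref{cor:sl2}}
By Ostrik \cite{Os}, the indecomposable module categories over $\Ccal(\slfrak(2),\ell)$ correspond to the ADE diagrams with Coxeter number $\ell+2$. Their modular invariants are those of \cite{CIZ}. In particular, $Z_{jj}$ is the multiplicity of $j+1$ as an exponent of the diagram. Type $A$ is the trivial module category. We apply Theorem \ref{thm:general} with $\Lambda=\{j\}$. Note that $\langle j\rangle$ contains the weight $2$.

\subsubsection{Type $E$}
The weights $1\leq j\leq\ell-1$ with $Z_{jj}\neq0$ are those listed in the corollary. Since $Z_{22}=0$, the module category is not trivial on any of them.

\subsubsection{Type $D$}
Here $\ell\geq4$ is even, and $Z_{jj}\neq0$ exactly when $j$ is even or $j=\ell/2$. If $j=\ell/2$ is even, then $Z_{jj}=2$. If $j=\ell/2$ is odd, then $\langle j\rangle$ contains the weight $1$, while $Z_{11}=0$. In both cases $\Mcal$ is not trivial on $\{j\}$.

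Finally, let $j\neq\ell/2$ be even. The category $\Mcal$ consists of the modules over an algebra $A$ whose summands are the weights $0$ and $\ell$. Recall that
$$
\Hom(a\boxtimes\bar b,L(\Mcal))=\Hom_{A|A}(\alpha^+(a),\alpha^-(b))\ ,
$$
compatibly with products, where $\alpha^\pm$ are the two induction functors to $A$-bimodules defined by the braiding and its inverse (cf.\ \cite{Os,FRS}). The even weights have trivial double braiding with $A$. So $\alpha^+=\alpha^-$ on $\langle j\rangle$ as tensor functors, and the identity morphisms define an embedding $L_{\{j\}}\to L(\Mcal)$. Since $Z_{jj}=1$, it follows that $\Mcal$ is trivial on $\{j\}$. \qed

\end{document}
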